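\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Ch}{\mathrm{Ch}}

\begin{document}

\title{Hyperbolic manifolds with one or two cusps of a given flat type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed flat manifold is the cross-section of both cusps of a finite-volume hyperbolic manifold with exactly two cusps, which is orientable if the flat manifold is. By a theorem of Long and Reid, two cannot be replaced by one in this statement. When nonorientable hyperbolic manifolds are allowed, we prove that one cusp suffices, as conjectured by Farrell and Zdravkovska, for every flat manifold with holonomy of odd order, and for all but finitely many flat manifolds with any given holonomy group.
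\end{abstract}

\maketitle

\section{Introduction}

A {\it link} of a cusp of a finite-volume hyperbolic manifold is a horospherical cross-section of the cusp. It is a closed flat manifold. The isometries of a hyperbolic manifold act transitively on its cusps precisely when the manifold is a regular cover of an orbifold with one cusp. Ratcliffe and Tschantz \cite{RT} used the flat geometry of a link to bound the degree of transitivity in dimension 3, proving a conjecture of Vogeler \cite{Vo}. In higher dimensions one first meets a question of existence: which flat manifolds occur as the link of the only cusp?

Hamrick and Royster \cite{HR} proved that every flat manifold bounds. Farrell and Zdravkovska \cite{FZ} conjectured that every flat manifold is the link of a one-cusped hyperbolic manifold. Long and Reid \cite{LR1} showed that this fails when the hyperbolic manifold is required to be orientable, because of the $\eta$-invariant. Every flat manifold is a link of some cusp of an arithmetic manifold \cite{LR2, McR}, but this gives no control over the other cusps, and Stover \cite{St} proved that the number of cusps of an arithmetic orbifold tends to infinity with the dimension. In dimension 4, there are one-cusped manifolds \cite{KM, KS}, and there are cusp-transitive manifolds with every link \cite{Ri, CR}. In higher dimensions, Ontaneda \cite{On} proved the analogue of the conjecture for pinched negative curvature. We prove the following theorem for constant curvature.

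\begin{theorem}\label{T:1}
Let $N$ be a closed connected flat manifold of dimension $d\geq 1$.
\begin{enumerate}
\item There is a connected hyperbolic $(d+1)$-manifold of finite volume with exactly two cusps, both with link diffeomorphic to $N$. It can be chosen orientable if $N$ is orientable.
\item If $N$ covers a flat manifold with even degree, or if the holonomy group of $N$ has odd order, then there is a hyperbolic $(d+1)$-manifold of finite volume with exactly one cusp, whose link is diffeomorphic to $N$.
\item For each finite group $H$, the conclusion of {\rm (2)} holds for all but finitely many flat manifolds, of all dimensions, with holonomy group $H$.
\end{enumerate}
\end{theorem}

The manifolds in (2) and (3) may be nonorientable. We do not know whether the conclusion of (2) holds for every $N$.

The proof has two parts. In \S 3 and \S 4, we show that cusps can be subtracted: the formal difference of the cusps of two suitable arithmetic manifolds, if it is nonnegative, is the set of cusps of a hyperbolic manifold. In \S 5, we construct two arithmetic manifolds whose cusps differ by a given flat double cover. They are glued from pieces, and at each stage the unmatched facets are cancelled by taking a finite difference of a lattice point count.

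Several ideas are borrowed. Our walls generalize the closed surfaces of Cooper and Futer \cite{CF}. Our regluing is a geometric form of the canonical completion of Haglund and Wise \cite{HaW}, as described by Shepherd \cite{Sh}. The induction on height in Lemma \ref{L:3}, and the gluing by colors in \S 5, follow Agol's paper \cite{A} and its appendix. The squaring argument in \S 6 is modeled on the Kahn--Priddy theorem \cite{KP}.

\section{Preliminary lemmas}

The case $d=1$ is classical, so let $d\geq 2$ and $n=d+1$. Let $V$ be $\R^d$ with a positive definite rational quadratic form $q$, and let $\Hn=V\times(0,\infty)$. The form $q(x)-yz$ determines the {\it rational} isometries and hyperplanes of $\Hn$. Let $\Gamma$ be the arithmetic group of isometries that preserve some $\Z$-lattice in $\Q^{n+1}$. Every rational isometry commensurates $\Gamma$. From now on, manifolds may be disconnected, and {\it virtually special} means virtually compact special.

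We use the following results.
\begin{enumerate}
\item[(A)] A product of finitely many geometrically finite subgroups of $\Gamma$ is closed in the profinite topology of $\Gamma$ (\cite{BHW} for one subgroup, and then \cite{MM}).
\item[(B)] Let $W$ be a relatively quasiconvex subgroup of a relatively hyperbolic group. Consider Dehn fillings in which $W$ contains the filling kernel of each maximal parabolic subgroup that it meets in an infinite group. If the filling is sufficiently long, then the quotient is hyperbolic relative to the filled peripheral groups \cite{O2}. Moreover, the image of $W$ is relatively quasiconvex, it is the induced filling of $W$, and its relative height is at most that of $W$. Geodesics of the cusped space that join points of the image lie uniformly near images of geodesics that join points of $W$ (\S 4 and \S 7 of \cite{GM1}).
\item[(C)] Let a virtually special hyperbolic group be hyperbolic relative to subgroups $P_i$. There are subgroups $\dot P_i$ of finite index in $P_i$ such that the filling with kernels $N_i\subset\dot P_i$ is hyperbolic and virtually special whenever each $P_i/N_i$ is (Theorem 2.7 of \cite{AGM}, extending a theorem of Wise).
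\item[(D)] Let a relatively hyperbolic group act cocompactly on a CAT(0) cube complex, so that each maximal parabolic subgroup fixes a vertex and each cube stabilizer is trivial or maximal parabolic. The quotient of the complex by the kernel of a sufficiently long filling is CAT(0). If the filled peripheral groups are virtually cyclic, the filled group is hyperbolic and virtually special (Corollary 6.6 and Theorem D of \cite{GM2}).
\end{enumerate}

\begin{lemma}\label{L:1}
For each $D\geq 1$ there is an $R$ with the following property. Let $\cA$ be a locally finite family of closed convex subsets of $\Hn$, among which are some disjoint horoballs. Suppose that each ball of radius $R$, whose center is interior to none of the horoballs, meets at most $D$ members of $\cA$. Let $J$ be a connected union of members of $\cA$ that contains each of the horoballs that it meets. Then $J$ has visual diameter at most $16De^{-t}$ from any point at distance $t>0$ from $J$. In particular, $J$ is quasiconvex.
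\end{lemma}
\begin{proof}
Let $p_A$ be the point of a member $A$ of $J$ nearest to the viewpoint, and let $t_A$ be its distance. Then $A$ is seen within the angle $2e^{-t_A}$ of $p_A$. Discard $A$ if $p_A$ is interior to one of the horoballs. The caps of radius $4e^{-t_A}$ about the remaining $p_A$ cover the view of $J$. So it suffices to show that a finite connected union of these caps has diameter at most $16De^{-t}$, where $t$ is the least of its $t_A$.

A counterexample with the fewest caps has diameter at most $(16D+8)e^{-t}$. Put $\tau=\log(2D+2)$ and $R=2\tau+16D+8$. The points $p_A$ with $t_A\leq t+\tau$ are within distance $R$ of each other, so there are at most $D$ of them. By minimality, the other caps form connected sets of diameter at most $16De^{-t-\tau}$. Hence the diameter is at most $8De^{-t}+(D+1)16De^{-t-\tau}=16De^{-t}$, which is a contradiction.
\end{proof}

A {\it wall} is a closed, connected, nowhere dense, quasiconvex subset $w$ of $\Hn$, together with two closed connected {\it halves} with union $\Hn$ and intersection $w$, such that the subgroup $\Gamma_w$ of $\Gamma$ preserving each half acts cocompactly on $w$. The group $\Gamma_w$ is convex cocompact.

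\begin{lemma}\label{L:2}
Let $\Pi$ be a half-space bounded by a rational hyperplane. Let $F$ be a finite subgroup of $\Gamma$ that preserves $\Pi$ and fixes $x\in\partial\Pi$, and let $\eta>0$. There is an $F$-invariant wall with a half that contains $\Pi$ and is seen from $x$ within the angle $\eta$ of $\Pi$.
\end{lemma}
\begin{proof}
Take finitely many $\Gamma$-orbits of rational hyperplanes, including that of $\partial\Pi$, such that each parabolic point lies on $d$ of them with independent directions. Put $D'=2(n+1)^2$ and $D=|F|(D'+1)+1$. Take $R$ from Lemma \ref{L:1}, and take $t$ with $16De^{-t}<\eta$. Choose a $\Gamma$-invariant family of horoballs, one at each parabolic point, more than $2R$ apart and more than $t$ from $x$, each meeting only those of our hyperplanes that pass through its center.

Let $\Gamma(p)$ be the principal congruence subgroup of large prime level $p$. Its index is at most $p^{(n+1)^2}$. Select the $F\Gamma(p)$-orbit of $\partial\Pi$, and select each other $F\Gamma(p)$-orbit of our hyperplanes independently with probability $p^{-1/2}$. The hyperplanes that meet a fixed ball lie in distinct $\Gamma(p)$-orbits, and each of the $d$ parallel families at a parabolic point meets at least $p$ orbits. A union bound over $\Gamma/\Gamma(p)$ shows that, with probability tending to 1:
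\begin{itemize}
\item the selected hyperplanes and the horoballs satisfy the hypothesis of Lemma \ref{L:1};
\item no selected hyperplane other than $\partial\Pi$ is within distance $t$ of $x$;
\item the selected hyperplanes cut each horosphere into uniformly bounded cells.
\end{itemize}

Let $J$ be the component containing $\partial\Pi$ of the union of the selected hyperplanes and the horoballs. By Lemma \ref{L:1}, the set $J$ is quasiconvex. Applying the lemma to the connected unions left when $\partial\Pi$ is omitted, we see that $J$ lies within the angle $\eta$ of $\partial\Pi$. Let $T$ be the component of $\Hn-J$ that contains the points seen at an angle more than $\eta$ from $\Pi$. Let $w=\partial T$, with halves $\overline T$ and $\Hn-T$. The halves are connected, so $w$ is connected, since $\Hn$ is unicoherent. The $\Gamma(p)$-translates of $w$ are locally finite and avoid the open horoballs, so $\Gamma_w$ acts cocompactly on $w$.

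The set $T$ is a convex polyhedron from which prisms over bounded cells of horospheres have been removed. Hence a geodesic joining two points of $w$ stays near $T$. It also stays near $J$, and therefore near $w$.
\end{proof}

A {\it wall system} is a union $\cW$ of finitely many $\Gamma$-orbits of walls such that the fixed points of each loxodromic element of $\Gamma$ have neighborhoods that are separated by a wall. Each axis has a translate that meets a fixed compact set. By Lemma \ref{L:2} and compactness, every finite set of walls lies in a wall system.

Fix a wall system $\cW$, and let $\cC$ be the dual CAT(0) cube complex \cite{HW2}. A vertex $v$ is a choice of one half of each wall, such that any two chosen halves meet and all but finitely many contain a given point. The intersection of the chosen halves is the {\it chamber} $\Ch(v)$, which may be empty. The vertices whose chambers contain a point $p$ span the {\it cube of} $p$. Two hyperplanes cross precisely when their walls meet. A wall is {\it at} $v$ if it is dual to an edge at $v$.

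Pairwise intersecting walls pass uniformly near a common point, since they are uniformly quasiconvex. Hence $\Gamma$ acts cocompactly on $\cC$. No loxodromic element fixes a point of $\cC$. A small horoball at a parabolic point $c$ lies in a chamber, and we denote its vertex also by $c$. No parabolic element preserves a wall, so $c$ is the only vertex fixed by a parabolic element that fixes $c$. Thus all other vertices, and all cubes of positive dimension, have finite stabilizers. By local finiteness, the stabilizer of $v$ acts cocompactly on the part of $\Ch(v)$ outside the horoballs.

Fix also a set $\cD$ of rational dilations, each fixing two parabolic points, that is closed under inverses and is a finite union of $\Gamma$-conjugacy classes. We require that it contain, for each parabolic point, a dilation of ratio 2 in coordinates with that point at infinity. Each $g\cW$, with $g\in\cD$, is a wall system for $\Gamma\cap g\Gamma g^{-1}$. We call $\cW$ and the $g\cW$ the {\it given systems}; walls belong to $\cW$ unless we say otherwise. Choose disjoint horoballs $B_c$, equivariantly, that miss all walls of the given systems.

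\begin{lemma}\label{L:3}
Let $G$ be hyperbolic relative to $P_1,\ldots,P_k$. Let $W$ be a relatively quasiconvex, virtually special subgroup that meets each conjugate of each $P_i$ in a finite group, and let $W'$ have finite index in $W$. There is a subgroup $K$, normally generated by elements of $W'$, such that $W$ has finite image in $G/K$, each $P_i$ injects, and $G/K$ is hyperbolic relative to the $P_i$. If $G$ is hyperbolic and virtually special, we can arrange that $G/K$ is too.
\end{lemma}
\begin{proof}
We induct on the height $h$ of $W$, which is finite \cite{HW1}. If $h=0$, then $W$ is finite. Otherwise, the infinite intersections of $h$ essentially distinct conjugates of $W$ fall into finitely many conjugacy classes. They have finite index in their commensurators $C_j$, which form an almost malnormal family. By \cite{O1}, the group $G$ is hyperbolic relative to the $P_i$ and the $C_j$. In this structure $W$ is relatively quasiconvex, of relative height less than $h$.

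Fill each $C_j$ along a deep subgroup of finite index that lies in a conjugate of $W'$, and fill each $P_i$ along the trivial subgroup. By (B) and (C), the image $\overline W$ is relatively quasiconvex and virtually special, and the quotient is hyperbolic and virtually special if $G$ is. Geodesics joining points of $W$ enter the horoballs of the $P_i$ to bounded depth. By (B) the same holds for $\overline W$, so $\overline W$ meets each conjugate of each $P_i$ in a finite group. Hence the height of $\overline W$ is its relative height, which is less than $h$.
\end{proof}

\begin{lemma}\label{L:4}
There are normal subgroups $K_0\subset\Gamma_0$ of $\Gamma$, and a virtually special convex cocompact subgroup $W$ of $K_0$, with the following properties.
\begin{enumerate}
\item The group $\Gamma_0$ has finite index, is torsion-free, preserves orientation, and lies in $g\Gamma g^{-1}$ for all $g\in\cD$. The stabilizer $\Lambda_c$ in $\Gamma_0$ of each parabolic point $c$ consists of translations.
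\item The group $\Gamma_0/K_0$ is free abelian. Each $\Lambda_c$ injects into it, and the images of $\Lambda_\infty$ and $\Lambda_0$ meet trivially.
\item For each wall $w$ of a given system, $W$ contains a conjugate of a subgroup of finite index in $\Gamma_w$.
\item If $w,w'$ are walls at one vertex of a given system, $\kappa\in K_0$, and $\kappa w'$ meets $w$, then $\kappa\in\Gamma_w\Gamma_{w'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (A), there is a normal subgroup $\Gamma''$ of finite index such that the distinct $\Gamma''$-translates of the convex hull of each wall are far apart. Write $\Gamma''_w=\Gamma''\cap\Gamma_w$. By Lemma \ref{L:1} with $D=2$, if $w$ meets $w'$, then $\Gamma''_w$ and $\Gamma''_{w'}$ lie in a common convex cocompact group $D(w,w')$. Only finitely many conjugacy classes of these groups are needed.

Let $v$ be a vertex of a given system, and let $T_v$ be the group of translations in $\Gamma$ that preserve the system and fix $v$. There are finitely many $T_v$-orbits of walls at $v$. For representatives $w,w'$, the elements $\gamma$ with $\gamma w'$ meeting $w$ form finitely many $(\Gamma''_w,\Gamma''_{w'})$-double cosets. By (A), there is a normal subgroup $\Gamma'$ of finite index such that every such $\gamma$ in $\Gamma'T_v$ lies in $\Gamma''_wT_v\Gamma''_{w'}$. We may assume that $\Gamma'$ satisfies (1), and that $0$ and $\infty$ are inequivalent under $\Gamma'$.

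By Klein's combination theorem, $\Gamma'$ has a convex cocompact subgroup $W_1$ that contains a conjugate of a subgroup of finite index in each $D(w,w')$. Likewise, it has a convex cocompact subgroup $W_2$ that contains a $\Gamma'$-conjugate of a subgroup of finite index in each $\Gamma$-conjugate of $W_1$.

Take a cusp of $\Gamma'$ and a nonzero homomorphism $\lambda$ from its group to $\Z$. Fill this cusp along a deep subgroup of finite index in $\ker\lambda$, and fill the other cusps along deep subgroups of finite index. By (D), the quotient is hyperbolic and virtually special. By (B), the group $W_2$ embeds in it as a quasiconvex subgroup with finite peripheral intersections. In particular, $W_2$ and $W_1$ are virtually special. Now apply Lemma \ref{L:3}. An infinite cyclic subgroup of a virtually special hyperbolic group is a virtual retract \cite{HaW}. We obtain a homomorphism to $\Z$ from a subgroup of finite index in $\Gamma'$. It is a nonzero multiple of $\lambda$ on the chosen cusp group, and it vanishes on the inequivalent cusp groups and on all $\Gamma$-conjugates of $W_1$.

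Do this for a basis of homomorphisms $\lambda$ at each cusp. Let $\Gamma_0$ be a normal subgroup of finite index on which all the resulting homomorphisms are defined. Let $K_0$ be the common kernel of their $\Gamma$-conjugates, and let $W=W_1\cap\Gamma_0$. Then (1), (2) and (3) hold.

For (4), let $w,w'$ be representatives as above, and suppose that $\kappa t_0w'$ meets $w$, with $t_0\in T_v$. Then $\kappa t_0=aa't$ with $t\in T_v$, $a\in\Gamma''_w$ and $a'\in\Gamma''_{tw'}$. The wall $tw'$ meets $w$, so $aa'$ lies in $D(w,tw')$ and has finite order modulo $K_0$. Hence so does the translation $t_0t^{-1}$. By (2), we have $t_0=t$, and so $\kappa=aa'$.
\end{proof}

\section{On Regluing Along Walls}

Let $X_0=\Hn/K_0$. Each cover $U$ of $X_0$ has walls, chambers and a cube complex, the images of those of $\Hn$. By Lemma \ref{L:4}, chambers embed in $U$, walls do not cross themselves in $U$, and distinct walls at a vertex have distinct images, which meet only if the walls meet. The walls of $X_0$ are compact. A family of subsets of covers of $X_0$ is {\it bounded} if their diameters, and the depths to which they enter the horoballs, are bounded.

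Suppose that we have a set $\cV$, and for each wall $w$ of $U$ a permutation $\sigma_w$ of $\cV$ with $\sigma_w^2=1$, such that $\sigma_w$ and $\sigma_{w'}$ commute whenever $w$ meets $w'$. There is then a cover $\widetilde U\to U$ that is the product with $\cV$ away from the walls, and in which crossing $w$ applies $\sigma_w$. No transversality is needed. Indeed, near a point $p$, choose a side of each wall through $p$. For $x$ near $p$ and off the walls, let $\theta(x)$ be the product of the $\sigma_w$ for which $x$ is not on the chosen side. The maps $(x,v)\mapsto(x,\theta(x)v)$ are local trivializations, and their transition functions extend as locally constant functions across the walls.

\begin{lemma}\label{L:5}
Suppose that the walls of $U$ are compact. Let a torsion-free group $C$ act on $U$ and on $\cV$, preserving these data, with finitely many orbits of pairs $(v,w)$ such that $\sigma_wv\neq v$. Let $O_v$ be an equivariant family of open subsets of $U$ such that $w\subset O_v$ whenever $\sigma_wv\neq v$. Let $O$ be their disjoint union, and let $\widetilde O$ be the corresponding open subset of $\widetilde U$. Suppose that $C$ acts freely and properly on $O$, and that $O/C$ is an open subset of a complete hyperbolic manifold $M$. Then replacing $O/C$ by $\widetilde O/C$ gives a complete hyperbolic manifold with the same volume and the same ends.
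\end{lemma}
\begin{proof}
If a wall through $p$ moves $v$, then $p\in O_{v'}$ for every $v'$ in the finite orbit of $v$ under the walls through $p$. Near $p$, these sheets of $O$ are reassembled into the same number of sheets of $\widetilde O$. The action of $C$ on $\widetilde O$ is therefore proper, and it is free, since $C$ is torsion-free. The manifold changes only along finitely many compact walls.
\end{proof}

We call this operation, as well as cutting and pasting along closed hypersurfaces, {\it regluing}. Subsets of $M$ disjoint from $O/C$ are not affected.

Let $Y$ be a cube complex with a local isometry to the cube complex of $U$. It determines permutations of its vertex set: $\sigma_w$ exchanges the ends of each edge dual to $w$. They are well defined, because each vertex has at most one edge dual to $w$. They commute when required, because two edges at a vertex whose walls meet in $U$ span a square.

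\begin{lemma}\label{L:6}
Use any one of the given systems. Let $U=\Hn/K'$ be a cover of $X_0$ with compact walls. Let $C\subset\Gamma$ be torsion-free, normalize $K'$, and preserve the system. Let $C$ act cocompactly on a cube complex $Y$ with an equivariant local isometry to the dual cube complex. Let $E\subset\Hn$ be open and $C$-invariant, and suppose that the cubes of the points of $E$ are lifted to $Y$, equivariantly and compatibly with faces. Suppose that $O_v\subset U$ contains the walls of the edges of $Y$ at $v$, and the image of each point of $E$ whose lifted cube contains $v$. Then a manifold that contains $O/C$ can be reglued so that it contains $E/C$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:5} to the permutations determined by $Y$. A point $p$ of $E$ off the walls determines a vertex $v$ of $Y$. Send $p$ to $(K'p,v)$. This map extends to an equivariant local isometry $E\to\widetilde O$. It is injective off the walls, since chambers embed in $U$, and so it is injective.
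\end{proof}

For an open subset $E$ of a cover $U$, let $Y(E)$ consist of the vertices whose chambers meet $E$, and the cubes of positive dimension all of whose walls meet $E$. This is a locally convex subcomplex of the cube complex of $U$, and Lemma \ref{L:6} applies to the preimages of $E$ and $Y(E)$. Taking $C=\pi_1U$ and $K'=K_0$, we obtain:
\begin{enumerate}
\item[($*$)] A bounded open subset of a cover with bounded walls can be produced by regluing a bounded number of bounded subsets of $X_0$.
\end{enumerate}

The walls at different cusps of $X_0$ may meet, or even coincide. The next lemma separates them. A {\it site} is a pair $(c,w)$, where $c$ is a parabolic vertex of $X_0$ and $w$ is a wall at $c$. Fix $R_0$ much larger than the diameters of the walls of $X_0$. Call a subgroup $\Sigma$ of finite index in $\Gamma$ {\it wide} if it contains $K_0$, the group $\Sigma/K_0$ is torsion-free, and each of its nontrivial elements moves every point of $X_0$ outside the horoballs more than $R_0$.

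\begin{lemma}\label{L:7}
Let $\Sigma$ be wide, and take a $\Sigma$-invariant set of sites. There is a tower of covers $U_k\to\cdots\to U_0=X_0$ with actions of $\Sigma/K_0$, each cover having an equivariantly marked lift of every parabolic vertex of $X_0$, such that:
\begin{enumerate}
\item The number $k$, and the degrees of the components over bounded subsets of $X_0$, are bounded independently of $\Sigma$ and of the set of sites.
\item Let $(c,w)$ be one of the sites, and let $\tilde w$ be the lift of $w$ at the marked lift of $c$ in $U_k$. No wall that meets $\tilde w$ is at any other marked vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\Sigma$ is wide, the sites can be colored invariantly with a bounded number $k$ of colors, so that sites of one color are more than ten wall diameters apart. Suppose that $U_{t-1}$ has been constructed. For a site $(c,w)$ of color $t$, lift $w$ at the marked lift of $c$. Let $Y_{c,w}$ be the finite complex formed by the cubes all of whose walls can be reached from this lift by at most two successive crossings. Let $\cV$ be the disjoint union of the vertex sets of these complexes, with the marked vertices $c\in Y_{c,w}$ identified to one point $*$. The complexes determine permutations of $\cV$, and so a cover $U_t$ of $U_{t-1}$. Mark the lifts of the marked vertices that lie in the sheet $*$.

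The walls that meet a bounded set move a bounded number of elements of $\cV$, which gives (1). The map $y\mapsto(y,y)$ lifts $Y_{c,w}$ to the cube complex of $U_t$. Its image contains the whole carrier of the lift of $w$ at $(c,*)$, and of every wall meeting this lift. Its only vertex in the sheet $*$ is $(c,*)$. So (2) holds for this site in $U_t$, and it persists in the later covers.
\end{proof}

By (1), the $\Gamma$-conjugates of $W$ act on the fibers of all these towers with orbits of bounded size. So there is a subgroup $W'$ of finite index in $W$ all of whose conjugates act trivially. Apply Lemma \ref{L:3} to $\Gamma$, $W$ and $W'$, and let $X=\Hn/K$. Then $K\subset K_0$, the walls of the given systems are compact in $X$, and $X$ covers every component of every $U_k$. As $\Gamma/K$ is hyperbolic relative to the cusp groups, neighborhoods of a fixed radius of two distinct horoballs of $X$ have uniformly bounded intersection.

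\section{On the Removal of Cusps}

Let $S_c=\partial B_c$. We use upper half-space coordinates in which $c=\infty$ and $S_c$ has height 1. For each wall at $c$, of each given system, choose a {\it home} in $S_c$, equivariantly under $\Gamma_0$. Fix $\rho$ so large that in $X$ each such wall lies within distance $\rho$ of its home, and, for each given system, each point of $\Ch(c)-B_c$ lies within distance $\rho$ of the point of $S_c$ above it.

A {\it cusp group} is a torsion-free subgroup $Q$ of $\Gamma$ that acts cocompactly on some $S_c$. Let $A\subset S_c$ be $Q$-invariant, and let $h>1$. Let $Z_c(A,h)\subset X$ be the union of the open $\rho$-neighborhood of $A$, the interior points of $B_c$ over the open Euclidean 1-neighborhood of $A$, and the points of $B_c$ of height more than $h$. For $A=S_c$, we get the $\rho$-neighborhood $Z_c$ of $B_c$. Let $|A|$ be the volume, modulo $Q$, of the Euclidean 1-neighborhood of $A$. For $Z=Z_c(A,h)$, the following hold with uniform bounds.
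\begin{enumerate}
\item[(a)] The homes of the walls at $c$ that meet $Z$, and the points of $Z\cap\Ch(c)$ of height at most $h$, lie over a bounded neighborhood of $A$.
\item[(b)] The complex $Y(Z)$ has $O(|A|)$ orbits of vertices $v\neq c$ under $Q$. For each of them, the union of $Z\cap\Ch(v)$ and the walls of $Y(Z)$ at $v$ is bounded.
\end{enumerate}
Statement (a) holds because the stabilizer of $c$ acts properly on $X$. Statement (b) follows from the compactness of the walls and the last sentence of \S 3.

The next three lemmas consume bounded subsets of $X_0$, directly or through ($*$). Fix a connected, relatively compact, open subset $E_0$ of $X_0$ that contains a $\Gamma_0$-translate of each of them. A regluing has {\it cost} $t$ if, besides the subsets of $M$ that are named, it uses $t$ copies of $E_0$ in $M$, all these subsets being disjoint.

\begin{lemma}\label{L:8}
Let $\Sigma$ be wide, with cusp groups $Q_c$, and let $A_c\subset S_c$ be a $\Sigma$-invariant family. Suppose that $M$ contains the part of $\Hn/\Sigma$ formed by the points within a suitable bounded distance of some $A_c$, and the points of the $B_c$ that lie above these or above height $h$. Then $M$ can be reglued, at cost $O(\sum|A_c|)$, so that it contains disjoint copies of the $Z_c(A_c,h)/Q_c$, one for each cusp of $\Hn/\Sigma$.
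\end{lemma}
\begin{proof}
Apply Lemma \ref{L:7} to the sites given by the edges at $c$ of the complexes $Y(Z_c(A_c,h))$. Let $R_t\subset U_t$ be defined like the set in the statement, using the marked horoballs and a fixed large radius. Suppose that $M$ contains the quotient of $R_{t-1}$ by $\Sigma/K_0$. Apply Lemma \ref{L:5} to $U_t\to U_{t-1}$, with $O_*=R_{t-1}$, and with each other $O_v$ a ball of large bounded radius about the wall of its site. These balls are supplied by ($*$). A path of bounded length that starts in the sheet $*$ can end in a sheet $v\neq *$ only near the site of $v$. Hence $R_t\subset\widetilde O$. After $k$ steps, $M$ contains the quotient of $R_k$.

For each $c$, map $X$ to $U_k$ so that $c$ goes to its marked lift. This map is $Q_c$-equivariant. Apply Lemma \ref{L:6} to $Z=Z_c(A_c,h)$ and $Y(Z)$, with $C=KQ_c$, over this component of $U_k$. For $O_c$ take a small neighborhood of the union of $Z\cap\Ch(c)$ and the walls of $Y(Z)$ at $c$. By Lemma \ref{L:7}(2), these neighborhoods can be chosen disjoint for distinct marked vertices, and so the $O_c/Q_c$ lie disjointly in $M$. The other $O_v$ are supplied by (b) and ($*$).
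\end{proof}

\begin{lemma}\label{L:9}
There is a constant $a_1$ with the following property. Let $g\in\cD$ fix $c$ and have ratio $m$, and let $Q'$ and $Q=gQ'g^{-1}$ be cusp groups at $c$. Suppose that $A$ contains the $a_1$-neighborhood of the vertical projection of $gA'$. A manifold that contains $Z_c(A,h)/Q$ can be reglued, at cost $O(|A'|)$, so that it contains $Z_c(A',h/m)/Q'$.
\end{lemma}
\begin{proof}
Let $Z=Z_c(A',h/m)$. Take the preimages of $Z$ and $Y(Z)$ in $\Hn$ and $\cC$, and move them by $g$. Apply Lemma \ref{L:6} with the system $g\cW$, the cover $U=X$, and the group $C=gKQ'g^{-1}$, which lies in $\Gamma$ by Lemma \ref{L:4}(1). By (a) and the choice of $\rho$, we may take $O_c=Z_c(A,h)$. By (b), the vertices outside the orbit of $c$ have trivial stabilizers, and their $O_v$ can be taken bounded. They are supplied by ($*$).
\end{proof}

\begin{lemma}\label{L:10}
There is a constant $a$ with the following property. Let $Q\subset\Lambda_c$ be a cusp group, and let $\cG$ be the union of the boundaries of the boxes of a $Q$-invariant tiling of $S_c$ by parallelepipeds. Let $A$ be the $a$-neighborhood of $\cG$, let $A'\supset A$, and choose a height $h_b>h$ for each orbit of boxes $b$. A manifold that contains $Z_c(A,h)/Q$ can be reglued so that it contains $Z_c(A',\max h_b)/Q$. This has cost $O(|A'|)$, and it uses one further subset of $X_0$ for each orbit of boxes, the {\rm dome} over $b$.

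The dome lies in an arbitrarily small neighborhood of the union of the lid $b\times\{h_b\}$, the points within a bounded distance of $A'\cap b$, and the points of $B_c$ above these of height at most $h_b$.
\end{lemma}
\begin{proof}
Choose $a_0$ so that the homes of crossing walls at $c$ are less than $a_0$ apart, and each point of $w\cap\Ch(c)$ lies over a point less than $a_0$ from the home of $w$. Put $a=a_0+1$. Let $J\subset X$ be the union of the walls at $c$ with home within $a_0$ of $\cG$, the part of $\Ch(c)$ over $\cG$, and the sets $b\times[h_b,\infty)$. Then $J$ is a closed subset of $Z_c(A,h)$, and its frontier is compact modulo $Q$. Choose a small invariant closed neighborhood $T$ of $J$ with smooth boundary, and a slightly larger open neighborhood $T'$. Put
$$E=\big(Z_c(A',\max h_b)\cup T'\big)-J.$$

The walls at $c$ that meet $E$ have homes more than $a_0$ from $\cG$. Split the vertex $c$ of $Y(E)$ into vertices $c_b$, one for each box, giving to $c_b$ the edges whose walls have homes in $b$. By the choice of $a_0$, the new complex still maps by a local isometry, and the cubes of the points of $E$ lift to it. Apply Lemma \ref{L:6} with $U=X_0$ and $C=KQ$. The set needed at $c_b$ is the dome over $b$, and the sets needed at the other vertices are bounded.

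The manifold now contains disjoint copies of $Z_c(A,h)/Q$ and $E/Q$, and each contains a collar of the closed hypersurface $\partial T/Q$. Cut along both copies of this hypersurface and reglue crosswise. The result contains $(T\cup E)/Q$.
\end{proof}

One more consequence of Lemma \ref{L:6} will be used twice. Take $Y=\cC$, $E=\Hn$ and $U=X$, and let $C$ be torsion-free of finite index in $\Gamma$.
\begin{enumerate}
\item[($**$)] If $M$ contains disjoint copies of $Z_c/Q$ for all the cusps of $\Hn/C$, then $M$ can be reglued at finite cost so that $\Hn/C$ is one of its components.
\end{enumerate}
This component contains the corresponding ends of $M$. We assume that $E_0$ is large enough for ($**$) as well.

\begin{theorem}\label{T:2}
Every relatively compact open subset of $X_0$ embeds isometrically in a closed orientable hyperbolic manifold.
\end{theorem}
\begin{proof}
We may enlarge $E_0$, so it suffices to embed $E_0$. We will shrink the cusps of a large abelian cover until they match those of a fixed cover, and then split off the fixed cover.

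Choose a homomorphism $\phi:\Gamma_0/K_0\to\Q^d$ that is injective on each $\Lambda_c$. We require that no nontrivial element of $\ker\phi$ move a point outside the horoballs by $R_0$ or less, or move $E_0$ to meet itself. We also require that none move a neighborhood of a horoball $B_c$, of a fixed radius large enough to contain the domes, to meet itself. These requirements exclude finitely many elements, and finitely many nontrivial cosets of each $\Lambda_c$. They hold on an open dense set of real homomorphisms, and so $\phi$ exists.

Choose coordinates so that $\Z^d\subset\phi(\Lambda_c)$ for all $c$. Let $\Sigma_j\subset\Gamma_0$ be the preimage of $2^j\Z^d$, and let $M_j=\Hn/\Sigma_j$. All the $M_j$ have the same number $k$ of cusps, represented by the same points $c$. Their cusp groups $Q_{c,j}$ map isomorphically onto $2^j\Z^d$. A dilation $g_c\in\cD$ of ratio 2 conjugates $Q_{c,j-1}$ to $Q_{c,j}$. Choose a continuous map $f:X_0\to\R^d$, equivariant under $\Sigma_0$, that on each of the $k$ horoballs $B_c$ is an affine function of the horizontal coordinate vanishing on the axis of $g_c$. It induces maps $M_j\to\R^d/2^j\Z^d$ that are bijective on each link.

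Take $m>kd$, and cut $\R/\Z$ into intervals of lengths $\ell_1<\cdots<\ell_m<\frac32\ell_1$. The products of these intervals tile $\R^d$ by boxes, with $m^d$ orbits indexed by $\{1,\ldots,m\}^d$. Scale this tiling by $2^j$ and pull it back to $S_c$. We get the boxes {\it of level} $j$, whose boundaries form a set $\cG_j$. Let $A_j$ and $A_j'$ be the neighborhoods of $\cG_j$ of radii $a$ and $2a+a_1$.

Fix a large $j_0$, then a much larger $j_1$, and then a very large $h$. Start with $M_{j_1}$; the group $\Sigma_{j_1}$ is wide. By Lemma \ref{L:8}, reglue it to contain disjoint sets $Z_c(A'_{j_1},h)/Q_{c,j_1}$. For $j=j_1-1,\ldots,j_0$, and at each cusp, use Lemma \ref{L:9} to pass from $A'_{j+1}$ and $Q_{c,j+1}$ to $A_j$ and $Q_{c,j}$. Then use Lemma \ref{L:10} to pass from $A_j$ to $A'_j$, or to $S_c$ if $j=j_0$. Put $\eta_j=2^{j-j_1}h$. At level $j$ we can choose all the lid heights in $(\eta_j,2\eta_j)$, since by induction the height that they must exceed is less than $2\eta_j$. Finally, use ($**$) to split off $M_{j_0}$. This component contains all the ends, so the rest is closed. All identifications preserve orientation.

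It remains to find in $M_{j_1}$, disjointly, all the sets that have been used, and one spare copy of $E_0$. The set named in Lemma \ref{L:8} lies above height $h$, or is mapped by $f$ to within a bounded distance of the boundaries of the boxes of level $j_1$.

Group the indices in $\{1,\ldots,m\}^d$ into diagonals parallel to $(1,\ldots,1)$. There are at most $dm^{d-1}$ diagonals. As $m>kd$, we can assign a box of level $j_1$ to each pair consisting of a cusp and a diagonal, and leave one box unassigned. For each pair, take its boxes of all levels $j_0<j<j_1$. Translate them by elements of $Q_{c,0}$ to be concentric with the assigned box, up to a bounded error. They are then strictly nested in the assigned box, with gaps at least a constant times $2^{j_0}$. Choose the lid heights to increase outward. If $j_0$ and $h$ are large, these domes are embedded and disjoint, and they miss the set named in Lemma \ref{L:8}.

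The unassigned box has room for a constant times $2^{j_1d}$ sets whose images under $f$ are disjoint and of bounded diameter. We need room for the $km^d$ domes of level $j_0$, and for
$$O(1)+\sum_{j\leq j_1}O(2^{j(d-1)})=O(2^{j_1(d-1)})$$
copies of $E_0$. This is available if $j_1$ is large.
\end{proof}

From now on, every cost can be met by adding closed components to $M$.

Let $\Gamma_1$ be the preimage in $\Gamma_0$ of $L(\Gamma_0/K_0)$, for a large integer $L$. If $\Sigma\supset K_0$ has finite index, $\Sigma/K_0$ is torsion-free, and $\Sigma\cap\Gamma_0\subset\Gamma_1$, then $\Sigma$ is wide. Indeed, a bounded power of each nontrivial element of $\Sigma/K_0$ is a nontrivial element of $\Gamma_1/K_0$. Call a cusp group $Q$ {\it deep} if $Q\cap\Gamma_0\subset\Gamma_1$.

Consider the free abelian group on the $\Gamma$-conjugacy classes $[Q]$ of cusp groups. For a finite manifold cover $M$ of $\Hn/\Gamma$, let $\partial M$ be the sum of its cusp groups. Let $\cB$ be the quotient by the following relations:
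\begin{itemize}
\item $\partial M=0$ whenever all the cusp groups of $M$ are deep;
\item $[Q]=[gQg^{-1}]$ whenever both are cusp groups at a point fixed by $g\in\cD$.
\end{itemize}
Define $\cB^+$ in the same way from the orientation-preserving subgroup of $\Gamma$.

\begin{theorem}\label{T:3}
If $[Q_1]+\cdots+[Q_k]=0$ in $\cB$, then there is a hyperbolic manifold of finite volume with exactly $k$ cusps, having disjoint neighborhoods isometric to the $Z_{c_i}/Q_i$. If the relation holds in $\cB^+$, the manifold can be oriented compatibly with these neighborhoods.
\end{theorem}
\begin{proof}
Say that a sum of cusp groups is {\it realized} if the conclusion holds for it. A sum of realized sums is realized. By Theorem \ref{T:2} and Lemma \ref{L:8}, the sum $\partial(\Hn/\Sigma)$ is realized when $\Sigma$ is wide. By Lemma \ref{L:9}, a realized sum stays realized when a term is dilated. By ($**$), it stays realized when a partial sum of the form $\partial M$ is removed.

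Let $M=\Hn/C$ have deep cusp groups. We claim that $\partial M+\partial M'$ is realized for some finite cover $M'$ of $\Hn/\Gamma$. Apply Lemma \ref{L:6} with $Y=\cC$, $E=\Hn$ and $U=X_0$. If $v$ is not parabolic, then $O_v$ is relatively compact, and it embeds in the quotient by some wide subgroup of $\Gamma_1$. Suppose that $v$ has cusp group $Q$. The group $Q$ injects into $\Gamma/K_0$, and it acts on $\Gamma_0/K_0$ through a finite group. Choose a $Q$-invariant subgroup $\Lambda'$ of $\Gamma_1/K_0$ that is rationally complementary to $Q\cap\Gamma_0$. The preimage of $\Lambda'\rtimes Q$ is wide and has cusp group $Q$ at $v$. The elements that move $O_v$ to meet itself form finitely many double cosets of $Q$. So $O_v/Q$ embeds in the quotient after $\Lambda'$ is replaced by a multiple.

Reglue the disjoint union of these quotients. The result is a finite cover of $\Hn/\Gamma$ with the same cusps as the union, and $M$ is one of its components. This proves the claim.

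By hypothesis, there are covers $M_+$ and $M_-$ with deep cusp groups such that $\partial M_+$ is changed into $\sum[Q_i]+\partial M_-$ by dilations. Realize $\partial M_++\partial M'$, perform the dilations, and remove $\partial M_-$ and $\partial M'$. In the case of $\cB^+$, every identification can be made to preserve orientation.
\end{proof}

\section{On Flat Double Covers}

Let $H$ be a finite group of rational linear isometries of $V$. Let $r$ be the inversion in the unit sphere, and let $F=H\times\langle r\rangle$. Choose $\Gamma$ to contain $F$, and let $\Lambda^\circ$ be its lattice of translations of $V$. We now choose $\cD$ and $\cW$. Afterwards we will put $\Lambda=\ell\Lambda^\circ$, for a large integer $\ell$, and $P=\Lambda\rtimes H$.

Take a finite $H$-invariant set of integral linear functionals on $\Lambda^\circ$ that contains a basis, and contains $\lambda\circ(1-h)$, when it is nonzero, for each $\lambda$ in the basis and each $h\in H$. The hyperplanes on which one of them takes a value in $\ell\Z$ divide $V$ into relatively open bounded {\it cells}. The group $P$ permutes the cells, and the fixed set of each element of $P$ is a union of cells. Choose $m_0$ so that $m_0$ times each vertex lies in $\Lambda$. This does not depend on $\ell$. Let $\cD$ contain the dilations $x\mapsto im_0x$ for $1\leq i\leq d+1$.

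Let a finite group act isometrically on a flat torus or a round sphere. There is an $s_0$ such that, for all small $\epsilon$, there is an invariant cover by balls of radius at most $\epsilon$, with Lebesgue number at least $\epsilon/s_0$, and with an invariant coloring by $s_0$ colors in which distinct balls of one color have disjoint closures. To see this, treat the fixed submanifolds in order of increasing dimension. Use balls centered at an invariant net of the part not yet well covered, and divide the radius by a large constant at each step. Each ball then meets a bounded number of others, and none in its own orbit.

Apply this to the action of $H$ on the unit sphere, and extend the caps to balls orthogonal to the sphere. We get an $F$-invariant family $\cA_1$. Apply it to $V/\Lambda^\circ$, at a scale smaller by a constant factor, to get a $(\Lambda^\circ\rtimes H)$-invariant cover $\cA_2$ of $V$. We arrange that each ball of $\cA_2$ whose closure meets the unit sphere lies in the union of $\cA_1$. Use different colors for the two families. The total number $s$ of colors does not depend on $\epsilon$.

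Fix $\epsilon$ so small that, for every $\ell$, each set of diameter at most $20s\epsilon$ at distance at least 1 from $\Lambda$ lies in the open star of a cell that is not a point of $\Lambda$. This is possible by the Lebesgue covering lemma, applied to the open stars of the vertices and to the link of the origin. Perturb the balls equivariantly to make them rational. By Lemma \ref{L:2}, choose for each ball, equivariantly, a wall whose {\it inner} half contains the half-space over the ball and is only slightly larger. Only finitely many $\Gamma$-orbits of walls arise. Let $\cW$ contain them.

The groups $K_0$, $\Gamma_0$ and $\Gamma_1$ can now be chosen. Take $\ell$ so that $\Lambda\subset\Gamma_1$ and the points of $\Lambda$ are more than 10 apart.

For a set $\cS$ of walls, we measure distance in the graph in which walls are adjacent when they meet. Call a function $\beta:\cS\to V$ {\it small} if for each $w\in\cS$ there is a point $x\notin\Lambda$ whose cell lies in the closure of the cell of $\beta(w')$ for all $w'$ within distance $s$ of $w$.

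\begin{lemma}\label{L:11}
There is a subgroup $\Gamma_2$ of finite index in $F\Gamma_1$, containing $r$, in which the stabilizer of $\infty$ is $P$. There is a retraction $\pi:\Gamma_2\to P$, trivial on $K_0\cap\Gamma_2$, whose linear part is the projection $F\Gamma_1\to H$. There is a $\Gamma_2$-invariant set $\cS\subset\cW$, with an invariant choice of inner halves and an invariant coloring by $1,\ldots,s$, such that:
\begin{enumerate}
\item distinct walls of one color are disjoint;
\item each parabolic point outside $\Gamma_2\infty$ is separated from $\infty$ by a wall of $\cS$;
\item there is a small $\pi$-equivariant function $\beta_0:\cS\to V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{L:4}(2), there is a homomorphism $\Gamma_0/K_0\to\Q^d$ that is the inclusion on $\Lambda_\infty$ and zero on $\Lambda_0$. Let $r$ act trivially on $\Q^d$, sum the $F$-conjugates of this homomorphism, and divide by $|H|$. The result is $F$-equivariant and is still the inclusion on $\Lambda_\infty$. It defines a homomorphism $\pi:F\Gamma_1\to\Q^d\rtimes H$ with $\pi(r)=1$. As $0$ and $\infty$ are inequivalent under $\Gamma_1$, the map $\pi$ is the identity on the stabilizer of $\infty$. The subgroup $\pi^{-1}(P)$ has finite index and contains $\Delta=\langle P,r\rangle$.

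Let $V_0$ be the complement in $V$ of the open unit balls about the points of $\Lambda$. The group $\Delta$ is geometrically finite, and its domain of discontinuity is $\Delta V_0$. Its limit points outside $\Delta\infty$ are conical, so they are not parabolic points of $\Gamma$. Take the $\Delta$-translates of the balls of $\cA_1$, and of those balls of $\cA_2$ whose closures lie in the interior of $V_0$. They cover $\Delta V_0$ and are properly colored. Their walls separate $\infty$ from every parabolic point outside $\Delta\infty$.

If one of these balls meets $V_0$, let $\beta_0$ of its wall be its center. Extend $\beta_0$ to the other balls by $\pi$-equivariance. This is consistent, since the balls that meet the unit sphere are invariant under $r$. All values are at distance at least 1 from $\Lambda$, and the values on walls that meet are within $10\epsilon$ of each other.

Let $w,w'$ run over representatives of the finitely many $\Delta$-orbits of these walls, and put $K_w=K_0\cap\Gamma_w$. The elements $\gamma$ with $\gamma w'$ meeting $w$ form finitely many $(K_w,K_{w'})$-double cosets. By (A), there is a subgroup $\Gamma_2$ of finite index in $\pi^{-1}(P)$, containing $\Delta$, such that each such $\gamma$ in $\Gamma_2$ has the form $a\delta a'$ with $a\in K_w$, $\delta\in\Delta$ and $a'\in K_{w'}$. Then $\delta w'$ meets $w$, we have $\pi(\gamma)=\pi(\delta)$, and $\gamma w'=w$ if and only if $\delta w'=w$.

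Let $\cS$ consist of the $\Gamma_2$-translates of our walls. It follows that the colors, the inner halves and $\beta_0$ extend equivariantly to $\cS$, that (1) holds, and that the values of $\beta_0$ on walls that meet are still within $10\epsilon$. By the choice of $\epsilon$, the function $\beta_0$ is small.
\end{proof}

Let $\widehat\Gamma$ be the group of pairs $(\gamma,p)\in\Gamma_2\times P$ such that $p$ and $\pi(\gamma)$ have the same linear part. It is an extension of $\Gamma_2$ by $\Lambda$. It acts on $\cC$ through $\gamma$, on $V$ through $p$, and so on functions $\cS\to V$. Let $K_1$ be the intersection of $K_0$ with the normal core of $\Gamma_2$ in $\Gamma$. We identify $K_1$ with the normal subgroup $K_1\times 1$ of $\widehat\Gamma$. A {\it labeling} is a small function $\cS\to V$ whose stabilizer contains $K_1$ and projects onto a subgroup of finite index in $\Gamma_2$. For example, $\beta_0$ is a labeling.

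For $0\leq j\leq s$, delete from $\cC$ the open carriers of the hyperplanes of $\cS$ with colors more than $j$. The components are convex subcomplexes, which we call {\it $j$-blocks}. An {\it assembly of level} $j$ consists of the following data.
\begin{enumerate}
\item[(i)] A $\widehat\Gamma$-set $\Omega$ with an equivariant map $\omega\mapsto Y(\omega)$ to the set of $j$-blocks, such that $\Lambda$ acts freely, with finitely many orbits, on each fiber.
\item[(ii)] An equivariant choice of a labeling $\beta_{\omega,v}$ for each $\omega\in\Omega$ and each vertex $v$ of $Y(\omega)$. If an edge $vv'$ of $Y(\omega)$ is dual to $w$, we require that $\beta_{\omega,v}=\beta_{\omega,v'}$ when $w\notin\cS$, and that they agree within distance $s-i$ of $w$ when $w$ has color $i$.
\end{enumerate}
Thus an assembly is a finite collection of finite covers of quotients of blocks, each with a homomorphism of its group to $P$.

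Let $j<s$. The hyperplanes of color $j+1$ cut each $(j+1)$-block into a tree of $j$-blocks. A {\it facet} of an assembly is a pair $(\omega,e)$, where $e$ is an edge of this tree at $Y(\omega)$. It is {\it inner} or {\it outer} according to the side of the wall $w$ of $e$ on which $Y(\omega)$ lies. The vertices of $Y(\omega)$ adjacent to $w$ are connected by edges whose walls meet $w$. By (ii), their labelings agree within distance $s-j-1$ of $w$. Call this common restriction the {\it label} of the facet. The {\it type} of an orbit of facets is the $\widehat\Gamma$-conjugacy class of the triple consisting of $e$, the label, and the stabilizer of $(\omega,e)$.

Call an assembly {\it balanced} if it has the same number of inner and of outer orbits of each type. There is then an equivariant bijection from inner to outer facets that preserves $e$ and the label. It joins the elements of $\Omega$ into trees, each mapping isomorphically to the tree of a $(j+1)$-block. These trees form an assembly of level $j+1$, which we say is obtained by {\it gluing}.

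\begin{lemma}\label{L:12}
For every assembly $\Omega$ of level $j<s$, there is an assembly $\Omega'$ such that $\Omega\sqcup\Omega'$ is balanced.
\end{lemma}
\begin{proof}
Let $\cV$ be the set of pairs $a=(\omega,v)$ with $v$ a vertex of $Y(\omega)$, and let $C_a$ be the stabilizer of $a$. The disjoint union of the $Y(\omega)$, modulo $K_1$, maps to $\cC/K_1$ by a local isometry. As in \S 3, it determines permutations $\sigma_w$ of $\cV/K_1$.

The stabilizer of $\beta_a$, modulo $K_1$, is virtually abelian, so its subgroups are separable. It acts properly on $\Hn/K_1$, in which walls are compact. Hence its elements that take a wall at $v$ to one meeting a wall at $v$ form finitely many double cosets of $C_aK_1$. Choose a subgroup $G_a$ of finite index in the stabilizer of $\beta_a$ that contains $C_aK_1$ and misses the other double cosets.

Replace each orbit $\widehat\Gamma/C_aK_1$ of $\cV/K_1$ by $\widehat\Gamma/G_a$, to get a quotient $\overline\cV$. If $w$ meets $w'$, each fiber of $\cV/K_1\to\overline\cV$ has at most one element that is moved by $\sigma_w$ or $\sigma_{w'}$. Using this element, we define permutations $\sigma_w$ of $\overline\cV$ with the same relations. The labelings descend to $\overline\cV$, and $\Lambda$ acts freely on $\overline\cV$ with finitely many orbits.

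These permutations define a cover of $\cC$ with fiber $\overline\cV$. Give its vertex $(z,[a])$ the labeling $\beta_a$. The labeling changes across $w$ only as it does across an edge of some $Y(\omega)$ dual to a $K_1$-translate of $w$. So the components of the cover form an assembly of level $s$. Cutting it into $j$-blocks gives a balanced assembly.

The map $(\omega,v)\mapsto(v,[\omega,v])$ lifts each $Y(\omega)$ to this cover and preserves labelings. It is injective, since an element of $G_a$ that fixes $v$ lies in $C_aK_1$, and $K_1$ acts freely on vertices. Thus the balanced assembly contains $\Omega$.
\end{proof}

Let $m$ be a positive multiple of $m_0$, and write $p^{(m)}$ for the conjugate of $p\in P$ by $x\mapsto mx$. Define $\psi_m\Omega$ to be the set $\Omega$, with $(\gamma,p)$ acting as $(\gamma,p^{(m)})$ did before. Replace each value $\beta(w)$ of each labeling by the barycenter of the cell of $\beta(w)/m$. The cells dilated by $m$ are unions of cells, and $x\notin\Lambda$ implies $x/m\notin\Lambda$. So the new functions are labelings, and $\psi_m\Omega$ is an assembly.

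Put $c_i=(-1)^{i+1}\binom{d+1}{i}$ for $1\leq i\leq d+1$. Then $\sum c_i=1$, and $\sum c_iu(i)=0$ for each polynomial $u$ of degree at most $d$ with $u(0)=0$.

\begin{lemma}\label{L:13}
Let $\Omega$ be an assembly of level $j<s$. The number of orbits of inner facets of $\psi_{im_0}\Omega$ of a given type is a polynomial in $i\geq 1$ of degree at most $d$, with constant term zero. The same holds for outer facets.
\end{lemma}
\begin{proof}
Put $m=im_0$. Consider one orbit of facets of $\Omega$, represented by a facet with edge $e$, wall $w$, label $\beta$ and stabilizer $C$. Choose $x\notin\Lambda$ for $w$ as in the definition of a small function. The orbits into which it splits in $\psi_m\Omega$ are represented by the translates of the facet by $t\in\Lambda/m\Lambda$. We claim that the type of such an orbit is determined, independently of $m$, by the cell $\tau$ of $(x+t)/m$ modulo $\Lambda$.

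The cell of $(\beta(w')+t)/m$ is the cell that one enters from $\tau$ in the direction $\beta(w')-x$. Hence $\tau$ determines the new label. For $(\gamma,p)\in C$, the map $p$ fixes $\beta(w)$. The new stabilizer consists of the pairs $(\gamma,p')$, where $(\gamma,p)\in C$, the isometry $p'$ has the linear part of $p$ and fixes $(\beta(w)+t)/m$, and $p'\in P$. As fixed sets of elements of $P$ are unions of cells, $\tau$ determines this group too. This proves the claim.

The number of $t$ that represent the same orbit is the index of the projection to $\Gamma_2$ of the new stabilizer in that of $C$, so it also depends only on $\tau$. The number that we want is therefore a fixed rational combination of the numbers $|(x+\Lambda)\cap m\tau|$.

Counting the points of $x+\Lambda$ is a $\Lambda$-invariant valuation on polytopes. By McMullen's theorem \cite{Mc}, its value on $iT$, for a closed polytope $T$ with vertices in $\Lambda$, is a polynomial in $i\geq 0$ of degree at most $d$. The constant term is $|(x+\Lambda)\cap\{0\}|=0$. Apply this to the closed faces of $m_0\tau$, and use inclusion and exclusion.
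\end{proof}

\begin{theorem}\label{T:4}
Let $Q$ be a torsion-free subgroup of finite index in $P$. Then $2[Q]=0$ in $\cB$, and $[Q']=0$ in $\cB$ for each subgroup $Q'$ of index 2 in $Q$. If $H$ preserves orientation, then $[Q]+[rQr]=0$ in $\cB^+$.
\end{theorem}
\begin{proof}
Let $\partial\Omega$ be the class of the $\widehat\Gamma$-set of pairs $(\omega,c)$, with $c$ a parabolic vertex of $Y(\omega)$, in the free abelian group on the conjugacy classes of stabilizers. Gluing does not change $\partial\Omega$, and $\psi_m$ induces an additive operation on these classes. Let $z_m$ be the class of the subgroup $\{(p^{(m)},p):p\in P\}$. As this subgroup projects onto $P$, we have $\psi_{m'}z_m=z_{mm'}$.

We construct, for each $j$, assemblies $\Omega_+$ and $\Omega_-$ of level $j$ such that
$$\partial\Omega_+-\partial\Omega_-=\sum a_mz_m,\qquad\sum a_m=1,$$
where each $m$ is a product of numbers $im_0$ with $i\leq d+1$.

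Let $Y_0$ be the 0-block that contains $\infty$. By Lemma \ref{L:11}(2), its stabilizer has one orbit of parabolic vertices. For $j=0$, let $\Omega_+$ be the quotient of $\widehat\Gamma$ by the graph of $\pi$ on this stabilizer, with the labeling $\beta_0$ at every vertex of $Y_0$. Let $\Omega_-$ be empty. Then $\partial\Omega_+=z_1$.

Given $\Omega_\pm$ of level $j<s$, form the formal sum
$$\sum_{i=1}^{d+1}c_i\,(\psi_{im_0}\Omega_+-\psi_{im_0}\Omega_-),$$
and let $\Omega_+$ and $\Omega_-$ now be the unions of its positive and of its negative terms. The required equation still holds, since $\sum c_i=1$. By Lemma \ref{L:13}, the new assemblies have equal numbers of inner orbits, and equal numbers of outer orbits, of each type. By Lemma \ref{L:12}, there is an $\Omega'$ such that $\Omega_-\sqcup\Omega'$ is balanced. Then $\Omega_+\sqcup\Omega'$ is balanced too. Gluing each of them completes the induction.

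At level $s$ the only block is $\cC$. Let $\chi:Q\to\Z/2\Z$ be a homomorphism, and let $\Theta$ be the quotient of $P\times\Z/2\Z$ by the graph of $\chi$. Let $\varepsilon:F\Gamma_1\to\langle r\rangle\cong\Z/2\Z$ be the projection, and let $(\gamma,p)$ act on $\Theta$ as $(p,\varepsilon(\gamma))$. The sets $(\Omega_\pm\times\Theta)/\Lambda$ are finite $\Gamma_2$-sets, and so they define finite covers $M_\pm$ of $\Hn/\Gamma_2$.

These covers are manifolds. Indeed, let $\gamma$ have finite order and fix a point. It has a unique lift $(\gamma,p)$ that fixes a given representative in $\Omega_\pm\times\Theta$, and this lift has finite order. As $p$ is conjugate into $Q$, we have $p=1$, and then $\varepsilon(\gamma)=0$. Hence $\gamma\in\Gamma_1$, and so $\gamma=1$. The cusp groups of $M_\pm$ are deep, since $\Gamma_2\subset F\Gamma_1$.

The sum $\partial M_\pm$ is an additive function of $\partial\Omega_\pm$. If $\chi$ is nontrivial, the class $z_m$ contributes $[(\ker\chi)^{(m)}]$, which equals $[\ker\chi]$ in $\cB$. Hence $[\ker\chi]=\partial M_+-\partial M_-=0$. If $\chi$ is trivial, then $M_\pm$ cover $\Hn/(\Gamma_2\cap\ker\varepsilon)$, and $z_m$ contributes $[Q^{(m)}]+[rQ^{(m)}r]$. Hence $[Q]+[rQr]=0$. If $H$ preserves orientation, then so does $\ker\varepsilon$, and this computation takes place in $\cB^+$.
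\end{proof}

\section{On Flat Covers of Even Degree}

We keep the notation of \S 5. Let $Q$ be a torsion-free subgroup of finite index in $P$. For a finite $Q$-set $x$, let $\nu(x)\in\cB$ be the sum of the classes of the stabilizers of its orbits.

\begin{theorem}\label{T:5}
If $x$ has even cardinality, then $\nu(x)=0$.
\end{theorem}
\begin{proof}
By Theorem \ref{T:4}, the function $\nu$ vanishes on each $Q$-set with a free equivariant involution. In particular, $2\nu=0$. Exchanging the factors is a free involution of the complement of the diagonal in $x\times x$. Hence $\nu(y(x^2-x))=0$ for all $y$, and so $\nu(x)=\nu(x^k)$ for all $k\geq 1$.

As in the proof of Theorem \ref{T:3}, the group $Q$ is one of the cusp groups of a torsion-free subgroup $\Sigma$ of finite index in $\Gamma$, all of whose cusp groups are deep. Fill the cusps of $\Sigma$ along deep subgroups of finite index, so that the action on $x$ factors through the image $\overline Q$ of $Q$. By (D), the filled group is hyperbolic and virtually special, and it acts on a CAT(0) cube complex in which cubes of positive dimension have trivial stabilizers. So no nontrivial element fixes two vertices, and the images of the cusp groups form a malnormal family of finite subgroups.

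The filled group is hereditarily conjugacy separable \cite{MZ}. Hence the centralizer of an element in the profinite completion is the closure of its centralizer \cite{Mi}, and the family stays malnormal in the completion. By compactness, there is a finite quotient $G$ in which the members of the family embed, two subgroups of $\overline Q$ are conjugate only if they are conjugate in $\overline Q$, and no nontrivial subgroup of $\overline Q$ is conjugate into another member.

Let $O^2(L)$ be the least normal subgroup of a finite group $L$ with quotient a 2-group. By Dress \cite{D}, for each subgroup $J=O^2(J)$ of a finite group, the Burnside ring localized at 2 contains an idempotent $e_J$ with the following marks. Its number of $L$-fixed points is 1 if $O^2(L)$ is conjugate to $J$, and is 0 otherwise.

Let $e$ be the sum of the $e_J$ for $\overline Q$, over the classes of $J$ with $|x^J|$ odd. All the marks of $x-e$ are even, so $x-e$ is nilpotent modulo 2. Hence $x^{2^k}\equiv e$ modulo 2 for large $k$, and $\nu(x)=\nu(e)$. As $|x|$ is even, the trivial group is not one of these $J$. So the corresponding sum of idempotents for $G$ restricts to $e$ on $\overline Q$, and to zero on the images of the other cusp groups. An odd multiple of this sum is a difference of two finite $G$-sets. The two resulting covers of $\Hn/\Sigma$ show that $\nu(e)=0$.
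\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Let $Q$ be a Bieberbach group with holonomy group $H$. Its extension class has finite order, so $Q$ embeds with finite index in $\Lambda'\rtimes H$ for a lattice $\Lambda'$ in $\Q^d$. Choose a rational $H$-invariant form $q$, and make the choices of \S 5. After a dilation, $Q\subset 2\Lambda\rtimes H\subset P$. By Bieberbach's theorem, the diffeomorphism type of $V/Q$ depends only on the group $Q$.

(1) Let $Q=\pi_1N$. By Theorems \ref{T:3} and \ref{T:4}, there is a manifold $M$ with exactly two cusps, whose groups are dilates $Q_1$ of $Q$ and $Q_2$ of $rQr$, as large as we please. It is orientable if $N$ is. We must put both cusps in one component.

Take a compact tube joining $B_\infty$ to $B_0$, and let $Y_1$ be the finite convex hull in $\cC$ of the cubes of its points. If the dilates are large, no nontrivial element of $Q_1$ takes a wall of $Y_1$ at $\infty$ to one meeting such a wall, and similarly for $Q_2$. The copies of $Y_1$ indexed by $Q_1*Q_2$, joined at the two parabolic vertices, then form a simply connected complex with a local isometry to $\cC$. This map is an embedding, and so $Q_1*Q_2\subset\Gamma$. Apply Lemma \ref{L:6} over $X$, with $E$ the union of the translates of the tube and of the two horoballs. Use $Z_\infty$ and $Z_0$ at the two vertices, and use ($*$) and Theorem \ref{T:2} at the others. After regluing, the tube joins the two cusps. Discard the closed components.

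(2) If $N$ covers $V/Q$ with even degree, then $[\pi_1N]=0$ by Theorem \ref{T:5}. Now let $Q=\pi_1N$ have holonomy of odd order and translation lattice $T$. The union of $Q/Q$ and $Q/T$ has even cardinality, so $[Q]+[T]=0$. As $T$ has index 2 in a subgroup of $\Lambda$, we have $[T]=0$. Hence $[Q]=0$. In both cases, apply Theorem \ref{T:3} and discard the closed components.

(3) By a theorem of Vasquez \cite{Va}, there is a number $n(H)$ such that each Bieberbach group $Q$ with holonomy group $H$ has a normal subgroup $A$ of translations for which $Q/A$ is a Bieberbach group of dimension at most $n(H)$. If $d>n(H)$, then $A\neq 0$. The group generated by $Q$ and $\frac12A$ is an extension of $Q/A$ by $\frac12A$, so it is torsion-free. It contains $Q$ with even index, and (2) applies. There are only finitely many flat manifolds of dimension at most $n(H)$.
\end{proof}

\section{Examples}

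\noindent{\bf Example 1.} For every flat manifold $N$, the product $N\times S^1$ double covers itself. A flat torus bundle over a circle, with fiber of dimension $k\geq 1$, covers a flat manifold with degree $2^k$. By Theorem \ref{T:1}(2), all these manifolds are links of one-cusped hyperbolic manifolds. By \cite{St}, the hyperbolic manifolds are nonarithmetic when their dimension is at least 30.

\vspace{.15in}
\noindent{\bf Example 2.} The orientable flat 3-manifolds with holonomy $\Z/3\Z$ and $\Z/6\Z$ have nonintegral $\eta$-invariants, and so they are not links of orientable one-cusped hyperbolic 4-manifolds \cite{LR1}. Thus the number two in Theorem \ref{T:1}(1) is best possible. By Example 1, each of them is the link of a nonorientable one-cusped hyperbolic 4-manifold.

\vspace{.15in}
\noindent{\bf Example 3.} The Hantzsche--Wendt 3-manifold has holonomy of order 4. It covers no flat manifold but itself, and it does so only with odd degree. Part (1) of Theorem \ref{T:1} applies to it, but part (2) does not.

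\section{Final Remarks}

Theorem \ref{T:1} leaves a factor of 2 between what is proved and the conjecture of Farrell and Zdravkovska without orientations.

\vspace{.15in}
\noindent{\bf Question 1:} Is every flat manifold the link of a one-cusped hyperbolic manifold that is allowed to be nonorientable?

\vspace{.15in}
\noindent By Theorems \ref{T:4} and \ref{T:5}, the class of $N$ in $\cB$ has order at most 2, and it equals the class of the cover of $N$ that corresponds to a Sylow 2-subgroup of the holonomy group. By Theorem \ref{T:3}, its vanishing would give a positive answer for $N$.

\vspace{.15in}
\noindent{\bf Question 2:} Is every crystallographic group the cusp group of a one-cusped hyperbolic orbifold?

\vspace{.15in}
\noindent The construction of the assemblies in \S 5 allows torsion. What is missing is a version of Theorem \ref{T:2} for orbifolds. It would be the main step toward the following extension of \cite{RT}.

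\vspace{.15in}
\noindent{\bf Problem 1:} For each $n$, determine the permutation groups induced by isometry groups on the cusps of hyperbolic $n$-manifolds of finite volume.

\end{document}
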